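\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{A gluing construction of arbitrary singular sets under two-sided Ricci bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use a semi-Ricci-flat ansatz to show that for $n\geq 6$, every closed subset of $S^{n-5}$ is the singular set of a noncollapsed limit of closed $n$-manifolds with bounded Ricci curvature. Such limits need not be locally contractible, and so need not be homeomorphic to real analytic varieties.
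\end{abstract}

\section{Introduction and background}

Let $(M_i,g_i)$ be closed Riemannian $n$-manifolds with
\begin{equation}\label{class}
|\Ric(g_i)|\leq C,\qquad \Vol(M_i,g_i)\geq v>0,\qquad \operatorname{diam}(M_i,g_i)\leq C,
\end{equation}
converging in the Gromov-Hausdorff sense to a metric space $X$. We would like to know how complicated $X$ can be. Write $\Sing(X)$ for the set of points with a non-Euclidean tangent cone, and $\Sing^k(X)$ for the set of points where no tangent cone splits off $\R^{k+1}$.

The regularity theory mainly controls the size of these sets. The complement of $\Sing(X)$ is an open $C^{1,\alpha}$ Riemannian manifold \cite{Anderson}\cite{CC}. The singular set has codimension at least four \cite{CN} and finite $(n-4)$-dimensional measure \cite{JN}, and each $\Sing^k(X)$ is $k$-rectifiable \cite{CJN}. Where the structure of $X$ is understood, it is far tamer than these statements require. For $n=4$ it is an orbifold \cite{CN}, and for polarised K\"ahler manifolds it is homeomorphic to a normal projective variety \cite{DS}. Huang and Ozuch \cite{HO} have obtained finer structure results for $n=5$.

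With only a lower Ricci bound, the picture is different. Menguy \cite{Menguy} found noncollapsed limits of infinite topological type. N. Li and Naber \cite{LN} found singular strata which are Cantor sets of positive measure, so that rectifiability is the best one can say; see also \cite{Mixed} for recent examples. These constructions give no upper bound on the Ricci curvature. It has been an open question whether the two-sided bound in (\ref{class}) excludes such behaviour (\emph{cf.} Naber's problem survey \cite{Naber} for this circle of questions). Must the singular strata be manifolds away from a null set? Must $X$ have locally finite topology, or even be homeomorphic to a real analytic variety, as in the polarised K\"ahler case?

We answer these questions in the negative in every dimension $n\geq 6$. The main work is the construction in Theorem \ref{main}, which leads to the following.

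\begin{thm}\label{singularset}
Let $n\geq 6$, $1\leq k\leq n-5$ and $0<\epsilon<1$, and let $K\subset S^k$ be any nonempty closed set. There are smooth metrics $g_i$ on $S^{n-2}\times S^2$ with
\[
|\Ric(g_i)-(n-1)g_i|\leq\epsilon,\qquad \Vol(g_i)\geq v(n)>0,
\]
and with $\sup_i\norm{\nabla^j\Ric(g_i)}_{L^\infty}<\infty$ for every $j$, whose Gromov-Hausdorff limit $X$ has these properties.
\begin{enumerate}
\item $\Sing(X)$ is bi-Lipschitz to $K$, and its complement is a smooth Riemannian manifold.
\item At each singular point the unique tangent cone is $\R^k\times C(S^{n-k-3}\times S^2)$. Thus $\Sing(X)=\Sing^k(X)\setminus\Sing^{k-1}(X)$.
\item No singular point has a neighbourhood homeomorphic to a manifold or an orbifold.
\end{enumerate}
\end{thm}

The diameters are bounded by Myers' theorem, so (\ref{class}) holds. We see that the Hausdorff dimension of the singular set can be any real number in $[0,n-5]$, and that for each $1\leq k\leq n-5$ the $k$-th stratum can be a Cantor set of positive $k$-dimensional measure. The topology can be equally bad.

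\begin{thm}\label{topology}
For every $n\geq 6$, one of the limits $X$ in Theorem \ref{singularset} is not locally contractible, and has $H_3(X;\Z)$ of infinite rank. In particular it is not homeomorphic to a real analytic variety or a CW complex. The limits in Theorem \ref{singularset} realise uncountably many homeomorphism types.
\end{thm}

\begin{rmk}
Our metrics are not Einstein, although in the limit $\Ric-(n-1)g$ vanishes to infinite order at the singular set. We do not settle the same questions for Einstein sequences, for $n=5$, or for the top stratum $k=n-4$.
\end{rmk}

The starting point is Y. Li's description of collapsing Calabi-Yau metrics on K3 fibred 3-folds \cite{Li}. There the fibres are Ricci-flat, and acquire cone points over a discriminant set in the base. The metric on the total space is approximated by a `semi-Ricci-flat' ansatz assembled from the fibres. The error is removed by inverting model operators in weighted spaces, with bounds uniform in the degeneration. The ansatz breaks down at the `quantisation scale', where the size of the vanishing cycle is comparable to the distance in the base over which that size changes, and a new model has to be glued in.

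We use this picture with the discriminant prescribed in advance. The base is $S^k$ and the discriminant is $K$. The fibres are B\"ohm's Ricci-flat smoothings of the cone over a product of two spheres \cite{Bohm1}\cite{Bohm2}, and the size $\lambda$ of the vanishing cycle tends to zero to infinite order at $K$. Then the quantisation scale is never reached, so the shape of $K$ plays no role. A profile of this kind was used by Simon \cite{Simon} to produce stable minimal hypersurfaces with arbitrary closed singular sets, and Theorem \ref{singularset} is an intrinsic analogue of his theorem.

The ansatz alone is not enough. Near the vanishing cycle its Ricci curvature has size $|\nabla^2\lambda|/\lambda$, which cannot stay bounded as $\lambda$ develops zeros. The key point is that this error can be removed fibre by fibre, \emph{with no equation imposed on $\lambda$}, because the fibrewise linearised operator has no growing invariant solutions. Each correction gains two powers of the local length scale, and we sum the corrections by Borel's method.

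\begin{rmk}
Constants may depend on the dimension, on $K$, and on the orders of derivatives and decay. They never depend on the choice of $\lambda$ within the family introduced in Section \ref{weighted}.
\end{rmk}

\section{Construction of the ansatz}

\subsection{The singular Einstein background}

Fix $p,q\geq 2$ and $k\geq 1$, and put $d=p+q$ and $n=k+d+1$. Let $\gamma_0,g_p,g_q$ be the unit round metrics on $S^k,S^p,S^q$. The metric
\[
g_Y=c_p^2g_p+c_q^2g_q,\qquad c_p^2=\frac{p-1}{d-1},\quad c_q^2=\frac{q-1}{d-1},
\]
on $Y=S^p\times S^q$ has $\Ric=(d-1)g_Y$, so the cone $C(Y)$ is Ricci-flat. The link of $\R^{k+1}\times C(Y)$ is the spherical join
\begin{equation}\label{join}
g_*=dr^2+\cos^2r\,\gamma_0+\sin^2r\,g_Y,\qquad 0<r\leq \pi/2,
\end{equation}
which satisfies $\Ric(g_*)=(n-1)g_*$. It is smooth at $r=\pi/2$. Its completion is singular along a copy of $S^k$ at $r=0$, with tangent cone $\R^k\times C(Y)$.

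We work on $M=S^{k+p+1}\times S^q$, and write points of the first factor as $(y\cos r,\theta\sin r)$ with $y\in S^k$ and $\theta\in S^p$. We identify $S^k$ with the subsphere $\{r=0\}$ of $S^{k+p+1}$. Then $g_*$ is a metric on $M\cap\{r>0\}$, and its completion is obtained from $M$ by collapsing every sphere $\{y\}\times S^q$, $y\in S^k$. We shall reinflate those spheres for which $y\notin K$.

\subsection{Geometry of the model fibre}

We use the following theorem of B\"ohm \cite{Bohm1}\cite{Bohm2}. For $p,q\geq 2$ there is a complete Ricci-flat metric
\[
d\rho^2+\alpha(\rho)^2g_p+\beta(\rho)^2g_q
\]
on $\R^{p+1}\times S^q$ which is asymptotic to $C(Y)$, in the sense that $\alpha'\to c_p$ and $\beta'\to c_q$ as $\rho\to\infty$. Here $\alpha$ is smooth and odd with $\alpha'(0)=1$, and $\beta$ is smooth, even and positive with $\beta(0)=1$. For $a=\log\alpha$ and $b=\log\beta$, Ricci-flatness means
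\begin{equation}\label{Bohm}
\begin{gathered}
a''+(pa'+qb')a'=(p-1)e^{-2a},\qquad b''+(pa'+qb')b'=(q-1)e^{-2b},\\
p(a''+a'^2)+q(b''+b'^2)=0.
\end{gathered}
\end{equation}
The deviation from the cone is measured by $\hat a=\log(\alpha/c_p\rho)$ and $\hat b=\log(\beta/c_q\rho)$. We also need four smooth even functions on $\R$,
\[
A_1=\frac{\rho\alpha'}{\alpha},\quad A_2=\frac{\rho\beta'}{\beta},\quad B_1=\frac{(p-1)\rho^2}{\alpha^2},\quad B_2=\frac{(q-1)\rho^2}{\beta^2}.
\]
Their values at the two ends are
\begin{equation}\label{ends}
(A_1,A_2,B_1,B_2)=\begin{cases}(1,0,p-1,0),&\rho=0,\\ (1,1,d-1,d-1),&\rho=\infty.\end{cases}
\end{equation}

\begin{lem}\label{decay}
Let $F$ be one of $\hat a$, $\hat b$, $A_i-1$, $B_i-(d-1)$. Then $F^{(l)}(\rho)=O(\rho^{-1-l+\varepsilon})$ as $\rho\to\infty$, for all $l\geq0$ and $\varepsilon>0$.
\end{lem}

\begin{proof}
With $D=\rho\partial_\rho$, the first equation in (\ref{Bohm}) becomes
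\[
D^2\hat a+(d-1+pD\hat a+qD\hat b)(1+D\hat a)=(d-1)e^{-2\hat a},
\]
and likewise for $\hat b$. This is an autonomous system in the variable $\log\rho$, and $(\hat a,\hat b,D\hat a,D\hat b)$ tends to its equilibrium $0$. The linearisation decouples in the unknowns $p\hat a+q\hat b$ and $\hat a-\hat b$, with characteristic polynomials
\begin{equation}\label{roots}
(s+1)(s+2d-2),\qquad s^2+(d-1)(s+2).
\end{equation}
The roots of the second polynomial are either real and less than $-2$, or have real part $-(d-1)/2\leq -3/2$. So all roots have real part at most $-1$, and the solution is $O(\rho^{-1+\varepsilon})$. Differentiating the system gives the same bound for all higher $D$-derivatives. Finally $A_1=1+D\hat a$ and $B_1=(d-1)e^{-2\hat a}$, and similarly for $A_2,B_2$.
\end{proof}

\subsection{Weighted spaces}\label{weighted}

From now on $\nabla$ without a subscript is the Levi-Civita connection of $\gamma_0$, a prime is $\partial_r$, and $D=r\partial_r$.

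Given a closed set $K\subset S^k$, choose a smooth function $\phi:S^k\to[0,1]$ with zero set $K$. Put $\mu=e^{-1/\phi}$, extended by zero on $K$. The size of the vanishing cycle will be a member of the family
\[
\Lambda=\{\lambda=\eta(\mu+\tau):\ 0<\eta\leq1,\ 0<\tau\leq \tfrac12\}.
\]
The parameter $\eta$ will make the error small, and $\tau\to0$ will give the degenerating sequence. Note that $0<\lambda<1$. For $j\geq1$ and $0<\varepsilon<1$ we have $|\nabla^j\mu|\leq C\phi^{-2j}\mu\leq C\mu^{1-\varepsilon}$. Hence $|\nabla^j\lambda|/\lambda\leq C\lambda^{-\varepsilon}$, and so
\begin{equation}\label{slow}
|\nabla^j\log\lambda|\leq C(j,\varepsilon)\lambda^{-\varepsilon}\qquad\text{for all }j\geq0,\ \varepsilon>0,\ \lambda\in\Lambda.
\end{equation}
This is the precise sense in which we stay away from the quantisation scale.

The local length scale is $\sigma=\sqrt{r^2+\lambda^2}$. Consider families $w=(w_\lambda)_{\lambda\in\Lambda}$ of smooth functions on $S^k\times[-1,1]$, or of tensor fields on $S^k$ depending smoothly on $r\in[-1,1]$. We write $w\in\W^m$ if the increasing seminorms
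\[
\norm{w}_{m,i}=\sup_{\lambda\in\Lambda}\ \max_{j+l\leq i}\ \sup\ \lambda^{1/(i+1)}\sigma^{l-m}|\nabla^j\partial_r^lw|
\]
are all finite. Equivalently, $|\nabla^j\partial_r^lw|\leq C\lambda^{-\varepsilon}\sigma^{m-l}$ for all $j,l$ and all $\varepsilon>0$. Thus a derivative along the fibre costs a factor $\sigma^{-1}$, while a derivative along the base costs almost nothing. Let $\W^m_{ev}$ consist of the elements which are even in $r$, and put $\W^\infty=\bigcap_m\W^m$.

By Leibniz' rule and (\ref{slow}), we have $\W^m\cdot\W^{m'}\subset\W^{m+m'}$ and $\lambda\W^m\subset\W^{m+1}\subset\W^m$. Both $\nabla$ and $D$ preserve $\W^m$ and $\lambda\W^m$. Fixed smooth functions lie in $\W^0$, and $r\in\W^1$. By the chain rule, $F(w)\in\W^0$ if $w\in\W^0$ takes values in a fixed compact subset of the domain of a smooth function $F$. Likewise $e^w\in\W^0$ if $w\in\W^0$ is uniformly bounded above.

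\begin{lem}\label{calculus}
\begin{enumerate}
\item If $F$ is smooth on $\R$ and $|F^{(l)}(\rho)|\leq C(l,\varepsilon)(1+|\rho|)^{m-l+\varepsilon}$ for all $l$ and $\varepsilon>0$, then $\lambda^mF(r/\lambda)\in\W^m$.
\item For $0<s\leq1$, we have $\norm{w(y,sr)}_{m,i}\leq s^{\min(m,0)}\norm{w}_{m,i}$.
\item If $w\in\W^m$ vanishes at $r=0$, then $w/r\in\W^{m-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), put $\rho=r/\lambda$. Then $1+|\rho|$ is comparable to $\sigma/\lambda\leq2/\lambda$, which handles the $r$-derivatives. A base derivative gives $\lambda^m(mF-\rho\,\partial_\rho F)\nabla\log\lambda$, and $mF-\rho\,\partial_\rho F$ satisfies the same hypothesis as $F$. For (2), use $s\sigma\leq\sqrt{s^2r^2+\lambda^2}\leq\sigma$. Statement (3) is clear where $|r|\geq\lambda$. Where $|r|\leq\lambda$, use $w/r=\int_0^1w'(y,sr)\,ds$ and $\lambda\leq\sigma\leq2\lambda$.
\end{proof}

Over $y\in S^k$ we place the B\"ohm metric scaled by $\lambda(y)$. Its logarithmic warping functions
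\[
a_\lambda=\log|\lambda\alpha(r/\lambda)|,\qquad b_\lambda=\log(\lambda\beta(r/\lambda))
\]
still solve (\ref{Bohm}) in the variable $r$. Unless an argument is shown, $A_i,B_i$ are evaluated at $r/\lambda$. Thus $Da_\lambda=A_1$ and $\nabla a_\lambda=(1-A_1)\nabla\log\lambda$, and similarly for $b_\lambda$. Lemmas \ref{decay} and \ref{calculus} give
\begin{equation}\label{coefficients}
A_i-1,\quad B_i-(d-1),\quad \nabla a_\lambda,\quad\nabla b_\lambda\quad\in\ \lambda\W^{-1}_{ev}\subset\W^0_{ev}.
\end{equation}

\subsection{The semi-Ricci-flat metric and its error}

Let $U=(u,v,h)$ consist of two functions and a symmetric 2-tensor on $S^k$, all depending on $r$. On $M\cap\{r\leq1\}$ we consider
\begin{equation}\label{metric}
g_U=dr^2+\gamma+e^{2a}g_p+e^{2b}g_q,\qquad a=a_\lambda+u,\quad b=b_\lambda+v,\quad\gamma=\gamma_0+h.
\end{equation}
We call $U$ \emph{admissible} if $U\in r^2\W^0_{ev}$, $U$ is uniformly bounded, and $\gamma\geq\gamma_0/10$. This is a convex condition. It makes $g_U$ a smooth metric across $r=0$. Indeed, in the coordinate $x=r\theta\in\R^{p+1}$,
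\begin{equation}\label{cartesian}
dr^2+e^{2a}g_p=f|dx|^2+\frac{1-f}{r^2}(x\cdot dx)^2,\qquad f=\frac{e^{2a}}{r^2},
\end{equation}
where $f$ is smooth and even in $r$, and equals $1$ at $r=0$.

By $O(p+1)\times O(q+1)$ symmetry we can write
\begin{equation}\label{components}
\Ric(g_U)-(n-1)g_U=\nu\,dr^2+2\xi\,dr+E,\qquad E=E_1e^{2a}g_p+E_2e^{2b}g_q+E_3,
\end{equation}
where $\nu,E_1,E_2$ are functions of $(y,r)$, $\xi$ is a 1-form on $S^k$, and $E_3$ is a symmetric 2-tensor on $S^k$. We concentrate on $\E(U)=(E_1,E_2,E_3)$, since the Bianchi identity will later take care of $\nu$ and $\xi$. Let $H=pa'+qb'+\frac12\Tr_\gamma\gamma'$ be the mean curvature of the level sets of $r$. The standard formulae for equidistant hypersurfaces and warped products give
\begin{align*}
E_1&=-a''-Ha'+(p-1)e^{-2a}+T_1,\\
E_2&=-b''-Hb'+(q-1)e^{-2b}+T_2,\\
E_3&=-\tfrac12\gamma''-\tfrac12H\gamma'+\tfrac12\gamma'\gamma^{-1}\gamma'+T_3,
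\end{align*}
where $T(U)=(T_1,T_2,T_3)$ contains no $r$-derivatives:
\begin{align*}
T_1&=-\Delta_\gamma a-\langle\nabla a,p\nabla a+q\nabla b\rangle_\gamma-(n-1),\\
T_2&=-\Delta_\gamma b-\langle\nabla b,p\nabla a+q\nabla b\rangle_\gamma-(n-1),\\
T_3&=\Ric(\gamma)-p(\Hess_\gamma a+\nabla a\otimes\nabla a)-q(\Hess_\gamma b+\nabla b\otimes\nabla b)-(n-1)\gamma.
\end{align*}
Here $\nabla a,\nabla b$ are regarded as 1-forms. Using (\ref{Bohm}) for $a_\lambda,b_\lambda$, we obtain
\begin{equation}\label{split}
\E(U)=-LU+Q(U)+T(U).
\end{equation}
With $z=pu+qv+\frac12\Tr_{\gamma_0}h$, the fibrewise linear operator $L$ is
\begin{equation}\label{L}
r^2LU=\begin{pmatrix}
D^2u+(pA_1+qA_2-1)Du+A_1Dz+2B_1u\\
D^2v+(pA_1+qA_2-1)Dv+A_2Dz+2B_2v\\
\frac12D^2h+\frac12(pA_1+qA_2-1)Dh
\end{pmatrix}.
\end{equation}
With $\kappa=pDu+qDv+\frac12\Tr_\gamma Dh$, the fibrewise nonlinearity $Q$ is
\begin{equation}\label{Q}
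r^2Q(U)=\begin{pmatrix}
-\kappa Du-A_1(\kappa-Dz)+B_1(e^{-2u}-1+2u)\\
-\kappa Dv-A_2(\kappa-Dz)+B_2(e^{-2v}-1+2v)\\
\frac12(Dh)\gamma^{-1}(Dh)-\frac12\kappa Dh
\end{pmatrix}.
\end{equation}

We now glue the family of B\"ohm metrics into the join. Fix a smooth cutoff function $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and set
\[
U_*=\Big(\log\frac{\sin r}{r},\ \log\frac{\sin r}{r},\ -\sin^2r\,\gamma_0\Big),
\]
\[
U_0=U_*-(1-\chi(4|r|))\big(\hat a(|r|/\lambda),\ \hat b(|r|/\lambda),\ 0\big).
\]
Both are admissible, as $\cos^21>1/4$. Lemma \ref{decay} gives $U_0-U_*\in\lambda r^2\W^\infty_{ev}$, because $\sigma\geq1/4$ on the support of this difference. The metric $g_{U_0}$ is our semi-Ricci-flat ansatz. It equals $g_*$ for $r\geq1/2$.

\begin{lem}\label{error}
\begin{enumerate}
\item Let $V\in\lambda r^2\W^m_{ev}$ with $m\geq-1$. Then $LV\in\lambda\W^m_{ev}$. If $U$ and $U+V$ are admissible, then
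\[
\E(U+V)-\E(U)+LV\in\lambda\W^{m+2}_{ev}.
\]
\item The error of the ansatz satisfies $\E(U_0)\in\lambda\W^{-1}_{ev}$.
\end{enumerate}
\end{lem}

\begin{proof}
The claim about $LV$ follows from (\ref{coefficients}) and (\ref{L}). Next, note that $\kappa-Dz=\frac12\Tr((\gamma^{-1}-\gamma_0^{-1})Dh)$. So each term of (\ref{Q}) is the product of a coefficient in $\W^0_{ev}$, a smooth function of $U$, and two components of $(U,DU)$. Its derivative along the segment $U+tV$ therefore contains a factor from $(V,DV)$ and a factor in $r^2\W^0_{ev}$. Integrating in $t$ and dividing by $r^2$, we find
\[
Q(U+V)-Q(U)\in\lambda r^2\W^m_{ev}\subset\lambda\W^{m+2}_{ev}.
\]
The expression $T(U)$ is a polynomial in $\gamma$, $\gamma^{-1}$, and the first and second base derivatives of $U,a_\lambda,b_\lambda$, all of which lie in $\W^0_{ev}$. Its derivative along the segment contains a factor $V$, $\nabla V$ or $\nabla^2V$. Hence $T(U+V)-T(U)\in\lambda r^2\W^m_{ev}$ as well, proving (1).

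By (1), it suffices to prove (2) for $U_*$. The expression $-LU_*+Q(U_*)$ is affine in $A_1,A_2,B_1,B_2$, with fixed smooth even coefficients. Suppose we replace these four functions by their values at infinity, and replace $\nabla a_\lambda,\nabla b_\lambda$ by zero in $T(U_*)$. This amounts to replacing the B\"ohm metric by the cone, which also solves (\ref{Bohm}). Then (\ref{split}) computes the error of the Einstein metric $g_*$, which is zero. By (\ref{coefficients}), the replacement changes $\E(U_*)$ by an element of $\lambda\W^{-1}_{ev}$.
\end{proof}

\section{Inverting the fibrewise operator}

The linear result we need has no solvability condition and no loss of weight.

\begin{prop}\label{inverse}
Let $m\geq-1$. For every $F=(F_1,F_2,F_3)\in\lambda\W^m_{ev}$ there is $V\in\lambda r^2\W^m_{ev}$ with $LV=F$.
\end{prop}

Put $Z=(V,DV)$ and $\tilde F=(0,(F_1,F_2,2F_3))$. By (\ref{L}), the equation $LV=F$ is a first order system
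\begin{equation}\label{system}
DZ=\mathcal A(r/\lambda)Z+r^2\tilde F.
\end{equation}
The matrix $\mathcal A(\rho)$ is affine in $A_i(\rho),B_i(\rho)$. Its coefficients act on tensors through the identity and $\Tr_{\gamma_0}$, so they commute with $\nabla$. It is smooth and even, has a limit $\mathcal A(\infty)$, and satisfies $|\mathcal A^{(l)}(\rho)|\leq C(1+|\rho|)^{-l}$. We shall integrate (\ref{system}) outwards from the vanishing cycle.

\subsection{Absence of growing solutions}

For $0<s\leq t\leq1$ and $\rho\in\R$, define the propagator $\Psi(t,s;\rho)$ by
\[
t\partial_t\Psi=\mathcal A(t\rho)\Psi,\qquad\Psi(s,s;\rho)=I.
\]
Then $\Phi_s(\rho)=\Psi(1,s;\rho)$ is smooth and even in $\rho$.

\begin{lem}\label{propagator}
For every $l\geq0$, we have $|\partial_\rho^l\Phi_s(\rho)|\leq C(l)\,s^{-1/2}(1+|\rho|)^{-l}$.
\end{lem}

\begin{proof}
We first compute the eigenvalues of $\mathcal A$ at the two ends, using (\ref{ends}) and (\ref{L}).
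\begin{itemize}
\item At $\rho=0$, the equations for $h$ and $v$ decouple and have exponents $0$ and $1-p$. The remaining diagonal block, for $u$, has characteristic polynomial $(s+1)(s+2p-2)$.
\item At $\rho=\infty$, the equation for $h$ decouples and has exponents $0$ and $1-d$. The remaining diagonal blocks, for $pu+qv$ and $u-v$, have the characteristic polynomials (\ref{roots}).
\end{itemize}
Thus no eigenvalue of $\mathcal A(0)$ or $\mathcal A(\infty)$ has positive real part. For each of these two matrices there is an inner product in which $\langle\mathcal AZ,Z\rangle\leq\frac18|Z|^2$. The same inequality with $\frac14$ holds for $\mathcal A(\rho)$ when $\rho$ is near the corresponding end. The remaining range of $\log|\rho|$ is a fixed compact interval. Gronwall's inequality on these three ranges gives
\[
|\Psi(t,s;\rho)|\leq C(t/s)^{1/4},
\]
uniformly in $\rho$.

For $t\leq1$ we have
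\[
|\partial_\rho^l(\mathcal A(t\rho))|\leq Ct^l(1+t|\rho|)^{-l}\leq C(1+|\rho|)^{-l}.
\]
By Duhamel's formula, $\partial_\rho^l\Phi_s$ is a finite sum of at most $l$-fold integrals over subsets of $[s,1]$ with respect to $dt/t$. In each integrand, propagators over consecutive intervals alternate with derivatives of $\mathcal A(t\rho)$ of total order $l$. Hence
\[
|\partial_\rho^l\Phi_s(\rho)|\leq Cs^{-1/4}(1+|\log s|)^l(1+|\rho|)^{-l},
\]
which implies the claim.
\end{proof}

\subsection{The right inverse}

\begin{proof}[Proof of Proposition \ref{inverse}]
Since $L$ involves no base derivatives, it commutes with multiplication by $\lambda$. So we may assume $F\in\W^m_{ev}$ and look for $V\in r^2\W^m_{ev}$. Define
\begin{equation}\label{solution}
Z(y,r)=r^2\int_0^1\Phi_s(r/\lambda)\,\tilde F(y,sr)\,s\,ds.
\end{equation}
By Lemmas \ref{propagator} and \ref{calculus}(1), each seminorm of $\Phi_s(r/\lambda)$ in $\W^0$ is $O(s^{-1/2})$. By Lemma \ref{calculus}(2), each seminorm of $\tilde F(y,sr)$ in $\W^m$ is $O(s^{-1})$. The integrand is therefore $O(s^{-1/2})$ in every seminorm of $\W^m_{ev}$, and $Z\in r^2\W^m_{ev}$.

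Now $\Phi_s(r/\lambda)$ propagates homogeneous solutions of (\ref{system}) from radius $sr$ to radius $r$. So (\ref{solution}) is the variation of constants formula, and $Z$ solves (\ref{system}). We take $V$ to be its first half.
\end{proof}

\section{Metrics with bounded Ricci curvature}

\subsection{Correcting the ansatz}

\begin{thm}\label{main}
There is an admissible $U$ with $U-U_*\in\lambda r^2\W^{-1}_{ev}$ such that $g_U=g_*$ for $r\geq1/2$. The resulting smooth metrics $g_\lambda$ on $M$ satisfy, for all $j,N\geq0$ and $\lambda\in\Lambda$,
\begin{equation}\label{mainestimate}
\big|\nabla^j_{g_\lambda}\big(\Ric(g_\lambda)-(n-1)g_\lambda\big)\big|_{g_\lambda}\leq C(j,N)\,\lambda^{1/2}\sigma^N\qquad\text{on }\{r\leq1\}.
\end{equation}
\end{thm}

\begin{proof}
\emph{Step 1: the tangential components.} We construct admissible $U_j$ with $\E(U_j)\in\lambda\W^{2j-1}_{ev}$, starting from $U_0$ and Lemma \ref{error}(2). Given $U_j$, Proposition \ref{inverse} provides
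\[
V_j=\lambda r^2w_j,\qquad w_j\in\W^{2j-1}_{ev},\qquad LV_j=\E(U_j).
\]
Since $\sigma\in\W^1_{ev}$, the cutoff functions $\chi(\sigma/\delta)$ are bounded in every seminorm of $\W^0$, uniformly in $\delta$. They are supported in $\{\sigma\leq2\delta\}$. Hence both
\[
\norm{\chi(\sigma/\delta)w_j}_{2j-2,j}\qquad\text{and}\qquad\sup|\chi(\sigma/\delta)V_j|
\]
are $O(\delta)$. Choose $\delta_j\leq2^{-j-3}$ so that both are at most $2^{-j-5}$, and put
\[
\tilde V_j=\chi(\sigma/\delta_j)V_j,\qquad U_{j+1}=U_j+\tilde V_j.
\]
The corrections have total size at most $1/16$, so $U_{j+1}$ is admissible. The difference $V_j-\tilde V_j$ is supported in $\{\sigma\geq\delta_j\}$, so it lies in $\lambda r^2\W^\infty_{ev}$. By Lemma \ref{error}(1),
\[
\E(U_{j+1})\equiv\E(U_j)-L\tilde V_j=L(V_j-\tilde V_j)\equiv0\pmod{\lambda\W^{2j+1}_{ev}}.
\]
This completes the induction.

Let $U=U_0+\sum_j\tilde V_j$. For each $\lambda$ this is a finite sum, and all corrections are supported in $\{\sigma\leq1/4\}$. In particular $g_U=g_*$ for $r\geq1/2$. For fixed $j,l$ and all $i\geq\max(l,j+1)$, our choices give $\norm{\chi(\sigma/\delta_i)w_i}_{2j-1,l}\leq2^{-i}$. Therefore $U-U_j\in\lambda r^2\W^{2j-1}_{ev}$ for every $j$, and $U$ is admissible. Applying Lemma \ref{error}(1) to $U_j$ and $U$ for every $j$, we conclude that
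\begin{equation}\label{tangential}
\E(U)\in\lambda\W^\infty_{ev}.
\end{equation}

\emph{Step 2: the normal components.} We now treat $\nu$ and $\xi$ in (\ref{components}). As in the cohomogeneity one theory \cite{EW}, they are controlled by the Bianchi identity and smoothness at $r=0$.

We need an initial bound on $\nu$. The Riccati equation and the last equation of (\ref{Bohm}) give
\begin{align*}
\nu={}&-p\Big(u''+2A_1\frac{u'}{r}+u'^2\Big)-q\Big(v''+2A_2\frac{v'}{r}+v'^2\Big)\\
&-\tfrac12\Tr_\gamma h''+\tfrac14|h'|_\gamma^2-(n-1).
\end{align*}
This vanishes if $U$ is replaced by $U_*$ and $A_1,A_2$ by $1$, because $g_*$ is Einstein. Since $U-U_*\in\lambda r^2\W^{-1}_{ev}$, we deduce from (\ref{coefficients}) that $\nu\in\lambda\W^{-1}_{ev}$.

Write $g_U=dr^2+G$. The contracted Bianchi identity for the tensor (\ref{components}) reads
\begin{equation}\label{bianchi}
\begin{aligned}
D\xi+rH\xi&=P_1:=r\big(\tfrac12\nabla(\nu+\Tr_GE)-\dv_GE\big),\\
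D\nu+2rH\nu&=P_2:=D(\Tr_GE)+\langle DG,E\rangle_G-2r\dv_G\xi.
\end{aligned}
\end{equation}
Explicitly, with $\sharp$ taken with respect to $\gamma$,
\begin{align*}
\Tr_GE&=pE_1+qE_2+\Tr_\gamma E_3,\\
\langle DG,E\rangle_G&=2p(A_1+Du)E_1+2q(A_2+Dv)E_2+\langle Dh,E_3\rangle_\gamma,\\
\dv_GE&=\dv_\gamma E_3+E_3\big((p\nabla a+q\nabla b)^\sharp,\cdot\big)-pE_1\nabla a-qE_2\nabla b,\\
\dv_G\xi&=\dv_\gamma\xi+\langle\xi,p\nabla a+q\nabla b\rangle_\gamma.
\end{align*}
The first three expressions lie in $\lambda\W^\infty_{ev}$ by (\ref{tangential}). The operator in the last line preserves each $\lambda\W^m$.

The volume density $J=e^{pa+qb}(\det\gamma/\det\gamma_0)^{1/2}$ satisfies $J'=HJ$ and vanishes at $r=0$. For each $\lambda$, the quantities $\nu$ and $\xi$ are bounded, since $g_U$ is smooth. So (\ref{bianchi}) integrates to
\begin{equation}\label{integrated}
\xi(r)=\int_0^1\frac{J(sr)}{J(r)}P_1(sr)\frac{ds}{s},\qquad
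\nu(r)=\int_0^1\Big(\frac{J(sr)}{J(r)}\Big)^2P_2(sr)\frac{ds}{s}.
\end{equation}
We have $J=|r|^pe^\psi$, where $\psi\in\W^0_{ev}$ and $\psi-q\log\sigma$ is uniformly bounded. Thus $\psi(sr)-\psi(r)$ is uniformly bounded above. By Lemma \ref{calculus}(2), every seminorm of $J(sr)/J(r)$ in $\W^0_{ev}$ is $O(s^p)$. The two integral operators in (\ref{integrated}) therefore preserve $\lambda\W^m$ for each $m\geq0$. As $P_1$ is odd, the first formula extends $\xi$ as an odd function of $r$.

Suppose $\nu\in\lambda\W^m$ with $m\geq-1$. Then $P_1$, and hence $\xi$, lies in $\lambda\W^{m+1}$. It follows that $P_2$, and hence $\nu$, lies in $\lambda\W^{m+2}$. By induction $\nu,\xi\in\lambda\W^\infty$.

\emph{Step 3: covariant derivatives.} We use fixed charts on $S^k$ and $S^q$, together with $x=r\theta$. In the notation of (\ref{cartesian}), the tensor (\ref{components}) equals
\[
E_3+E_2e^{2b}g_q+E_1f|dx|^2+2\,\frac{\xi}{r}\,(x\cdot dx)+\frac{\nu-E_1f}{r^2}(x\cdot dx)^2.
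\]
By smoothness and $O(p+1)$ symmetry, $\nu=E_1$ at $r=0$. Lemma \ref{calculus}(3) then shows that both quotients lie in $\lambda\W^\infty_{ev}$. It also shows that $r^{-1}\partial_r$ maps $\W^m_{ev}$ to $\W^{m-2}_{ev}$, and on functions of $r$ we have $\partial_{x_i}=x_ir^{-1}\partial_r$. So all coordinate derivatives of this tensor are $O(\lambda^{1-\varepsilon}\sigma^N)$, for every $N$ and $\varepsilon>0$.

In the same way, the coefficients of $g_U$ and $g_U^{-1}$, with their derivatives up to order $j$, are $O(\lambda^{-\varepsilon}\sigma^{-N_j})$ for some $N_j$. Converting coordinate derivatives into covariant ones gives (\ref{mainestimate}).
\end{proof}

\subsection{The limit space}

Let $g_S$ be the round metric on $S^{k+p+1}$, and extend $\sigma$ by the value $1$ on $\{r>1\}$. Since $U$ is admissible, $e^a$ is comparable to $r$ and $e^b$ is comparable to $\sigma$. Hence on all of $M$,
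\begin{equation}\label{equivalence}
C^{-1}(g_S+\sigma^2g_q)\leq g_\lambda\leq C(g_S+\sigma^2g_q).
\end{equation}

\begin{proof}[Proof of Theorem \ref{singularset}]
Take $q=2$ and $p=n-k-3\geq2$, so that $M=S^{n-2}\times S^2$. Let $g_i=g_{\lambda_i}$, where $\lambda_i=\eta(\mu+2^{-i})$ and $i\geq1$. Since $\lambda_i\leq\eta$, the estimate (\ref{mainestimate}) gives the Ricci bounds once $\eta$ is fixed small enough. The volume is at least the $g_*$-volume of $\{r\geq1/2\}$.

\emph{The limit.} By (\ref{equivalence}), the distance functions $\dist_i$ of $g_i$ are uniformly Lipschitz on $M\times M$. After passing to a subsequence, they converge uniformly to a pseudometric $\dist_\infty$. The associated metric space $X$ is the Gromov-Hausdorff limit. The limit of $\sigma$ vanishes exactly on $K\subset\{r=0\}$. So by (\ref{equivalence}), two distinct points have distance zero exactly when they lie on the same sphere $\{y\}\times S^2$ with $y\in K$. As $M$ is compact, $X$ is homeomorphic to the quotient of $M$ in which each of these spheres is collapsed to a point. Again by (\ref{equivalence}), the set of collapsed points is bi-Lipschitz to $K$, and we identify it with $K$.

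The metrics $g_i$ are bounded in $C^\infty_{loc}$ on $M\setminus(K\times S^2)$. Near a point with $y\notin K$, this holds because $\lambda_i$ is bounded below. Near a point with $0<r\leq1$, it holds because $\hat a(r/\lambda_i)$, $\hat b(r/\lambda_i)$ and $U-U_*$ are $O(\lambda_i^{1/2})$ with all derivatives. Passing to a further subsequence and using (\ref{equivalence}), we see that $X\setminus K$ is a smooth Riemannian manifold.

\emph{Tangent cones.} Fix $y_0\in K$, and let $\Omega_t=\{r+\dist_{\gamma_0}(y,y_0)\leq t\}\subset M$. Let $\dist_*$ be the pseudometric on $M$ defined by $g_*$. We claim that
\begin{equation}\label{cones}
\sup_{\Omega_t\times\Omega_t}|\dist_\infty-\dist_*|=o(t)\qquad\text{as }t\to0.
\end{equation}
Fix $0<\delta<1$, and take $i$ so large that $2^{-i}\leq t^2$. Then $\lambda_i=O(t^2)$ on $\Omega_{Ct}$. By (\ref{equivalence}), almost minimising paths between points of $\Omega_t$, for either $g_i$ or $g_*$, have length $O(t)$ and stay in $\Omega_{Ct}$ for a suitable $C$. On this set both metrics are at least $(1-o(1))\gamma_0$. Outside the tube $\{r\leq\delta t\}$ we have $r/\lambda_i\to\infty$ and $|U-U_*|\leq C\lambda_i^{1/2}\sigma$, so there $g_i=(1+o(1))g_*$.

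Take an almost minimising path for one of the two metrics. If it meets the tube, let $y',y''$ be the base points of its first and last visits. The portion between these visits has length at least $(1-o(1))\dist_{\gamma_0}(y',y'')$. Replace it by a path which moves radially to $r=\delta t$, follows the $\gamma_0$-geodesic from $y'$ to $y''$, moves within $S^p\times S^2$, and returns radially. In either metric the replacement has length at most
\[
(1+o(1))\dist_{\gamma_0}(y',y'')+C\delta t.
\]
Hence $|\dist_i-\dist_*|\leq C\delta t+o(t)$ on $\Omega_t\times\Omega_t$. Letting $i\to\infty$, and recalling that $\delta$ is arbitrary, we get (\ref{cones}).

For both pseudometrics, $\Omega_t$ contains the ball of radius $t/C$ around $y_0$. So $X$ has the same tangent cones at $y_0$ as the join, namely the single cone $\R^k\times C(Y)$. The vertex of $C(Y)$ is its only singular point, so $C(Y)$ splits off no line. This proves (1) and (2).

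\emph{Local topology.} The projection $M\to S^{n-2}$ descends to a map $\pi:X\to S^{n-2}$. It has a continuous section, obtained by fixing a point of $S^2$, and its fibre over $y_0\in K$ is a single point. Let $O\subset S^{n-2}$ be a small ball around $y_0$. Then $X'=\pi^{-1}(O\setminus\{y_0\})$ is a punctured neighbourhood of $y_0$ in $X$. The section carries small spheres around $y_0$ to cycles arbitrarily close to $y_0$. Applying $\pi$ shows that they are nonzero in $H_{n-3}(X';\Q)$.

Suppose $(X,y_0)$ were locally homeomorphic to $(\R^n/\Gamma,0)$ for a finite group $\Gamma\subset O(n)$. These cycles would eventually lie in a smaller punctured neighbourhood homotopy equivalent to $S^{n-1}/\Gamma$. But $H_{n-3}(S^{n-1}/\Gamma;\Q)=0$, a contradiction. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{topology}]
Let $K$ consist of distinct points $y_1,y_2,\ldots$ together with their limit $y_\infty$, which differs from all of them. View $S^3$ as $[0,1]\times S^2$ with each end collapsed to a point. Let $c_j$ be a minimising geodesic in $S^{n-2}$ from $y_\infty$ to $y_j$. Since its endpoints lie in $K$, the map $c_j\times\mathrm{id}$ descends to a map $\Sigma_j:S^3\to X$.

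Choose continuous functions $\varphi_i:S^{n-2}\to[0,1]$ with $\varphi_i(y_i)=1$ and $\varphi_i=0$ on $K\setminus\{y_i\}$. Then $\varphi_i\times\mathrm{id}$ descends to a map $\Pi_i:X\to S^3$. The degree of $\Pi_i\circ\Sigma_j$ is
\[
\varphi_i(y_j)-\varphi_i(y_\infty)=\delta_{ij}.
\]
So the classes of the $\Sigma_j$ are linearly independent in $H_3(X;\Z)$. Their images shrink to $y_\infty$, so no neighbourhood of $y_\infty$ is contractible in $X$. On the other hand, CW complexes are locally contractible, and so are real analytic varieties, being locally triangulable \cite{Loj}.

Finally, for any $K$, Theorem \ref{singularset} identifies $K$ with the set of non-manifold points of $X$. Hence the homeomorphism type of $X$ determines that of $K$. There are uncountably many homeomorphism types of closed subsets of a circle, for example among the countable compact ordinals.
\end{proof}

\begin{rmk}
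Theorem \ref{main} holds for all $p,q\geq2$. When $p+q\geq9$ the roots in (\ref{roots}) are real. So the construction does not rely on the oscillation around the cone which produces B\"ohm's compact Einstein metrics in low dimensions.
\end{rmk}

\subsection{Open directions}

We end with some speculation, none of which is used above.

The first question concerns the top stratum. The natural attempt is to use Eguchi-Hanson fibres. But the analogue of $L$ then has the exponent $+2$ at infinity, coming from the Berger deformation of $S^3/\Z_2$, and the proof of Lemma \ref{propagator} fails. We expect a solvability condition forcing $\lambda^2$ to be approximately harmonic on the base. Unique continuation should then prevent it from vanishing on a set of positive measure, unless it vanishes identically. This is consistent with the possibility that $X$ is always an orbifold outside a closed set of codimension five (\emph{cf.} \cite{HO}). If that is true, Theorem \ref{singularset} shows that the exceptional set can be an arbitrary closed subset of an $(n-5)$-sphere.

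The second question is whether the sequence can be made Einstein. The Borel summation and the infinite order vanishing of $\mu$ both belong to the smooth category, while Einstein metrics are real analytic. We would not expect an arbitrary $K$ to occur. It would already be interesting to decide whether a compact noncollapsed Einstein limit can have infinitely many isolated singular points.

\end{document}
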